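\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\e{\epsilon}
\def\p{\partial}
\def\R{\mathbb R}
\numberwithin{equation}{section}
\begin{document}

\title{Complete manifolds with pinched sectional or Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete manifold of dimension $n\ge3$ whose sectional and scalar curvatures satisfy $K\ge\e S\ge0$, for some $\e>0$, is compact or flat. This replaces the curvature operator by the sectional curvature in a theorem of Ni and Wu, and removes their curvature bound. One cannot go on to the Ricci curvature: for every $n\ge4$ we construct a complete noncompact manifold with bounded curvature and $\Ric\ge\e Sg>0$, which disproves the Hamilton--Ni conjecture. Compactness does follow from $S>0$ and $|\Ric|^2\le cS^2$ with $c<\frac1{n-1}$, and this constant is optimal.
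\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(M^n,g)$ is a connected complete Riemannian manifold. We write $R$ for its curvature operator, $K_{ij}=R_{ijij}$ for the sectional curvatures, $S$ for the scalar curvature and $\Ric_0$ for the traceless Ricci tensor. The scalar part of $R$ is $R_{\rm I}=\frac{S}{n(n-1)}{\rm I}$. The tensor $G=\frac12Sg-\Ric$ is divergence free, so that
\begin{equation}\label{bianchi}
\int\chi\langle G,\nabla^2f\rangle=-\int G(\nabla\chi,\nabla f)=\int f\langle G,\nabla^2\chi\rangle
\end{equation}
when $\chi$ has compact support.

Ni and Wu \cite{NW} proved that $M$ is compact if $n\ge3$, the curvature is bounded, and $R\ge\delta R_{\rm I}>0$. They also restated the conjecture from \cite{N05} that pinching of the Ricci tensor suffices. The strongest extension of their theorem so far, due to Deruelle, Lee, Schulze, Simon and Topping \cite{DLSST}, assumes PIC1 pinching and rests on the Ricci flow.

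In this paper we work with the Bianchi identity in place of the flow. We prove that any pointwise pinching of the \emph{sectional} curvature suffices (Theorem \ref{sec}), and that the conjecture on the \emph{Ricci} curvature is false in every dimension $n\ge4$ (Theorem \ref{counter}). We also find the optimal bound on $|\Ric|/S$ which forces compactness (Theorem \ref{sharp}).

\section{Two estimates on the Hessian}

When $\Ric\ge0$ we freely use volume comparison, the Gaussian heat kernel bound \cite{LY}, the inequality $|\nabla e^{s\Delta}f|\le e^{s\Delta}|\nabla f|$, and the following two facts \cite{SC}. If the measure is normalized so that the ball $B_r$ has volume one, then $\sup_{B_{r/2}}|h|\le C_n\|h\|_{L^2(B_r)}$ for harmonic $h$. Functions $u$ supported in $B_r$ satisfy the Nash inequality
$$\|u\|_2^{2+4/n}\le C_n\big(r^2\|\nabla u\|_2^2+\|u\|_2^2\big)\|u\|_1^{4/n}.$$

The first estimate says that the resolvent of $\Delta$ almost preserves upper bounds on the Hessian.

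\begin{proposition}\label{hess}
Assume $K\ge0$, and normalize the measure so that $B_r=B_r(x)$ has volume one. Suppose that on $B_{4r}$
$$v-\tau\Delta v=f,\qquad \nabla^2f\le\lambda g,\qquad |\nabla v|+|\Delta v|\le A,$$
where $\lambda\ge0$, and that $\kappa:=\int_{B_{4r}}S^2\le A$. Let $W$ be the positive part of $\nabla^2v-(\lambda+\sqrt\tau)g$. Then for $0<\tau\le\tau_0(n,r,A)$,
$$\int_{B_r}|W|^2\le C(n,r,A)\,\tau\kappa .$$
\end{proposition}

\begin{proof}
Let $H=\nabla^2v$. The Bochner formula gives $\int_{B_{3r}}|W|^2\le\int_{B_{3r}}|H|^2\le C$. Commuting derivatives,
$$\Delta H_{ij}=\nabla_i\nabla_j\Delta v+\nabla_k(R_{kijl}v_l)+\nabla_i(R_{jl}v_l)+(R_{il}H_{lj}-R_{ikjl}H_{kl}).$$
We pair this with $\chi^2W$, where $0\le\chi\le1$ is a cutoff function in $B_{3r}$. As in Berger's argument for Codazzi tensors, the last term contributes $\sum_{i<j}K_{ij}(H_{ii}-H_{jj})(W_{ii}-W_{jj})\ge0$ in an eigenbasis. Also
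$$\langle\nabla^2\Delta v,W\rangle\ge\tau^{-1}\langle H-\lambda g,W\rangle\ge\tau^{-1}|W|^2+\tau^{-1/2}|W|.$$
Taking the positive part is the projection onto a convex cone, so $\langle\nabla H,\nabla W\rangle\ge|\nabla W|^2$ and $\langle\nabla_kH,W\rangle=\frac12\nabla_k|W|^2$ almost everywhere. Integrating by parts and using $|R|\le CS$, we get
\begin{equation}\label{cacc}
\int\chi^2\big(|\nabla W|^2+\tau^{-1}|W|^2+\tau^{-1/2}|W|\big)\le C\int|\nabla\chi|^2|W|^2+C\kappa .
\end{equation}
Now we run De Giorgi's iteration. Let $y_j$ be the integral of $|W|^2$ over the ball of radius $(2+2^{-j})r$. The Nash inequality for $\chi^2|W|$, together with (\ref{cacc}), gives
$$y_{j+1}\le C\,16^j\,\tau^{\frac2{n+2}}(y_j+\kappa)^{1+\frac2{n+2}}.$$
For small $\tau$ it follows that either some $y_j\le\kappa$, or $y_j\to0$. In both cases $\int_{B_{2r}}|W|^2\le\kappa$. One more application of (\ref{cacc}) finishes the proof.
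\end{proof}

The second estimate is a weighted form of the inequality behind the almost-Schur lemma of De Lellis and Topping \cite{DT}.

\begin{proposition}\label{weight}
Assume $\Ric\ge0$, $n\ge4$ and $0<\alpha<n-2$. Let $\Gamma>0$ be smooth and superharmonic on an open set $\Omega$, and put $w=\Gamma^{\alpha/(n-2)}$. Then the traceless Hessian $H_0$ of any $v\in C_c^\infty(\Omega)$ satisfies
$$\int|H_0|^2w^{-1}\le\frac{n-1}n\Big(\frac{n+\alpha}{n-\alpha}\Big)^2\int(\Delta v)^2w^{-1}.$$
\end{proposition}

\begin{proof}
Put $X=\nabla v$, $H=\nabla^2v$, $h=\Delta v$, $\xi=-\frac1{n-2}\nabla\log\Gamma$ and $\gamma=\frac{\alpha+n-2}2>1$. Then $\dv\xi\ge(n-2)|\xi|^2$. Integrating the divergences of $w^{-1}(HX-hX)$ and $\frac12w^{-1}|X|^2\xi$ gives
\begin{gather*}
\int\big(|H|^2-h^2+\alpha H(X,\xi)-\alpha h\langle X,\xi\rangle\big)w^{-1}\le0,\\
\int\big(H(X,\xi)+\gamma|X|^2|\xi|^2\big)w^{-1}\le0 .
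\end{gather*}
Write $|H_0|^2=\frac{n-1}na^2$ with $a\ge0$, and $q=|X||\xi|$. Then $|H_0(X,\xi)|\le\frac{n-1}naq$. Multiply the first integrand by $\frac n{n-1}$, the second by $\frac{n\alpha}\gamma$, and add. The result is at least $w^{-1}$ times
$$a^2-h^2-\frac\alpha\gamma\big((\gamma+n-1)a+(\gamma-1)|h|\big)q+n\alpha q^2 .$$
Minimizing in $q$, we find that the norms in $L^2(w^{-1})$ satisfy
$$\|a\|^2-\|h\|^2\le\frac\alpha{4n\gamma^2}\big((\gamma+n-1)\|a\|+(\gamma-1)\|h\|\big)^2 .$$
This is an equality when $\|h\|/\|a\|=\frac{n-1-\gamma}{1+\gamma}=\frac{n-\alpha}{n+\alpha}$, and it fails for every smaller ratio.
\end{proof}

\section{Manifolds with pinched sectional curvature}

Hamilton \cite{H} showed that a complete strictly convex hypersurface with pinched second fundamental form is compact. Intrinsic versions were proved by Chen and Zhu \cite{CZ} and by Ni and Wu \cite{NW}. Brendle and Schoen \cite{BS} weakened the hypothesis to pinching of the complex sectional curvature. After further work of Lee--Topping \cite{LT2} and Deruelle--Schulze--Simon \cite{DSS2}, it was shown in \cite{DLSST} that {\it a complete manifold for which $R-\delta R_{\rm I}$ lies in the closed PIC1 cone, with $0<\delta<1$, is compact or flat.} All these intrinsic results use cones preserved by the Ricci flow. For $n\ge4$ and small $\e$, the condition below neither implies nor follows from PIC1 pinching.

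\begin{theorem}\label{sec}
Let $(M^n,g)$ be complete, with $n\ge3$. Assume that for some $\e>0$ all sectional curvatures satisfy
\begin{equation}\label{pin}
K\ge\e S\ge0 .
\end{equation}
Then $M$ is compact or flat.
\end{theorem}

Since $R\ge\delta R_{\rm I}>0$ implies (\ref{pin}) and $S>0$, this contains the theorem of \cite{NW}. It also contains those of \cite{BS} and, for $n\ge3$, of \cite{H}.

\begin{proof}
For $n=3$ this is a special case of the theorem of \cite{LT1} recalled in Section 4. Let $n\ge4$, and suppose that $M$ is noncompact and not flat. With $\delta=(n-1)\e\le\frac1n$ we have
\begin{equation}\label{ell}
\e Sg\le G\le(\tfrac12-\delta)Sg .
\end{equation}
Fix $p\in M$, let $d=d(p,\cdot)$, and put
$$k(r)=\frac{r^2}{|B_r(p)|}\int_{B_r(p)}S .$$
We shall show that $k$ is bounded, and then contradict this by a growth estimate.

\smallskip
{\it Step 1. The measure $S\,dvol$ is doubling.} Let $d_x=d(x,\cdot)$ and $y=(9-d_x^2)_+$. By (\ref{ell}) and Hessian comparison,
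$$\langle G,\nabla^2y^q\rangle\ge qy^{q-2}S\big(4\e(q-1)d_x^2-(n-2)y\big)$$
as distributions. For large $q$ the right side is nonnegative outside $B_1(x)$, at least $cS$ on $B_2(x)\setminus B_1(x)$, and at least $-CS$ on $B_1(x)$. The left side has integral zero. After scaling, $\int_{B_{2r}(x)}S\le C\int_{B_r(x)}S$ for all $x$ and $r$. In particular $k>0$.

\smallskip
{\it Step 2. An $L^2$ bound.} Given any sequence $r_i\to\infty$, rescale $g$ by $r_i^{-2}$ and normalize the measure so that $B_1(p)$ has volume one. We drop the index $i$ and write $k=k(r_i)=\int_{B_1(p)}S$. An annulus means a set $\{L^{-1}\le d\le L\}$ with $L>1$ fixed, and constants may depend on $L$. By doubling, the integrals of $1$ and of $S/k$ over an annulus lie between positive constants. The same holds for a ball of fixed radius at bounded distance from $p$.

Let $b$ be the supremum of $0$ and the Busemann functions of all rays from $p$. It is convex and $1$-Lipschitz, and $b/d\to1$ at infinity by Toponogov's theorem. Let $\rho$ and $\tilde b\ge0$ be sufficiently fine Greene--Wu smoothings \cite{GW} of $d^2/2$ and $b$, and put $\beta=\tilde b^2/2$. Then $\rho$, $\beta$ and $b^2/2$ differ from $d^2/2$ by $o(1)(1+d^2)$ as $i\to\infty$, and their gradients are at most $C(1+d)$. On fixed balls,
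\begin{equation}\label{sand}
\nabla^2\rho\le(1+o(1))g,\qquad\nabla^2\beta\ge\nabla\tilde b\otimes\nabla\tilde b-o(1)g .
\end{equation}
The functions $\rho-\beta$ and $d^2/2-\beta$ are uniformly semiconcave and tend to zero, so their gradients tend to zero too. Thus almost everywhere on annuli, $\nabla\rho$ and $\nabla\beta$ equal $d\,\nabla d+o(1)$, and $\nabla\tilde b=\nabla d+o(1)$.

Put $t=\frac12\log2\rho$. Below, $\chi$ stands for $\chi(t)$ with $0\le\chi\in C_c^\infty(\R)$. Integrate the nonnegative tensors $2g-\nabla^2\rho$ and $g+\nabla^2\beta$ against $g$ and against $G$, with a Lipschitz cutoff. By (\ref{bianchi}) and (\ref{ell}), on fixed balls
\begin{equation}\label{mass}
\int|\nabla^2f|\le C,\qquad\int S|\nabla^2f|\le Ck
\end{equation}
for $f=\rho,\beta$, and hence also for $f=\chi$.

Consider Lovelock's tensor $P_{ijkl}=\frac14\delta^{ijab}_{klcd}R_{abcd}$, formed with the generalized Kronecker symbol. It is divergence free by the second Bianchi identity. Hence
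\begin{equation}\label{love}
\nabla_i(P_{ijkl}\rho_k\beta_{jl})=P_{ijkl}\rho_{ik}\beta_{jl}-Q(\nabla\rho,\nabla\beta),\qquad Q_{km}=\tfrac12P_{ijkl}R_{ijml}.
\end{equation}
In any orthonormal frame, $Q_{11}$ is the sum of the four-dimensional Gauss--Bonnet integrands of the coordinate $4$-planes containing $e_1$. By the observation of Chern and Milnor \cite{C}, each of these has the form
$$K_{12}K_{34}+K_{13}K_{24}+K_{14}K_{23}+R_{1234}^2+R_{1342}^2+R_{1423}^2$$
in a suitable basis of the $4$-plane. So $Q_{11}\ge3\e^2S^2$, while $|Q|\le CS^2$. It follows that $Q(\nabla\rho,\nabla\beta)\ge cS^2$ on annuli for large $i$.

Next, $P_{1212}=\sum_{3\le a<b}K_{ab}\ge0$ in every orthonormal frame. Therefore $P_{ijkl}(2g_{ik}-\rho_{ik})(g_{jl}+\beta_{jl})\ge0$, which gives
$$P_{ijkl}\rho_{ik}\beta_{jl}\le CS(1+|\nabla^2\rho|+|\nabla^2\beta|).$$
Integrating (\ref{love}) against $\chi$ and using (\ref{mass}), we obtain
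\begin{equation}\label{L2}
\int_AS^2\le Ck\quad\text{for every annulus }A.
\end{equation}
Thus $k\le C\int_AS\le C\sqrt k$. As the sequence was arbitrary, $k(r)$ is bounded.

\smallskip
{\it Step 3. A growth estimate.} For $0<\tau<1$ let $J_\tau=\int_0^\infty e^{-s}e^{s\tau\Delta}ds$ and $v=v_\tau=J_\tau\rho$. Then $v-\tau\Delta v=\rho$ and $|\nabla v|\le C(1+d)$. Since $\Delta d^2\le2n$ and $\Delta b^2\ge0$,
\begin{equation}\label{res}
-o(1)(1+d^2)\le v-\rho=\tau\Delta v\le n\tau+o(1)(1+d^2).
\end{equation}
We write $\approx$, $\lesssim$ and $\gtrsim$ for relations that hold up to an error which vanishes when first $i\to\infty$ and then $\tau\to0$ along a fixed sequence.

Push the measures with densities $1$, $S/k$ and $G(\nabla d,\nabla d)/k$ forward to the $t$-line. Along a subsequence they converge to nonzero measures $a$, $\sigma$ and $F$, with $\e\sigma\le F\le(\frac12-\delta)\sigma$. By (\ref{bianchi}), (\ref{mass}) and (\ref{res}),
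\begin{equation}\label{weak}
\int\chi\Delta v\approx-\int_\R\chi'a,\qquad\frac1k\int\chi\langle G,\nabla^2v\rangle\approx-\int_\R\chi'F .
\end{equation}
The first relation gives $0\le a'\le na$. So $a$ is a positive locally Lipschitz function, and we put $N=a'/a$. The second relation also holds with $\beta$ in place of $v$, and then (\ref{sand}) gives $F'\ge F$. In particular $F$ and $\sigma$ are locally bounded functions.

Apply Proposition \ref{hess} to $v$, with $\lambda=1+o(1)$, on boundedly many small balls covering the support of $\chi$. Together with (\ref{L2}) it gives $\int\chi S|W|\le C\sqrt\tau\,k$. Since $\langle\Ric,\nabla^2v\rangle\le(\lambda+\sqrt\tau+|W|)S$, we conclude that
\begin{equation}\label{grow}
-\int_\R\chi'F\gtrsim\frac1{2k}\int\chi S(\Delta v-2).
\end{equation}

Call the sequence $r_i$ {\it good} if $\frac1k\int\chi S\Delta v\approx\int_\R\chi N\sigma$ for all $\chi$. For a good sequence, (\ref{grow}) and $F'\ge0$ give $F'\ge\frac12(N-2)_+\sigma$. A convex combination with $F'\ge F$ yields
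$$F'\ge2\delta F+(\tfrac12-\delta)(N-2)_+\sigma\ge(N-2+2\delta)F .$$
Hence $\sigma(t)\ge c\,a(t)e^{(2\delta-2)t}$ for large $t$. By volume comparison, the shell $\{L/e\le d\le L\}$ occupies a fraction at least $c_n$ of $B_L(p)$. So for all large $L$,
$$\liminf_{i\to\infty}\,k(Lr_i)/k(r_i)\ge cL^{2\delta},$$
with $c>0$ independent of $L$. To reach a contradiction, it remains to find a good sequence such that
\begin{equation}\label{slow}
k(Lr_i)\le L^\delta k(r_i)\quad\text{for all }L\ge1 .
\end{equation}

\smallskip
{\it Step 4. The case of a half-line.} Since $k$ is bounded, we can choose $r_i$ to maximize $k(r)r^{-\delta/2}$ on $[i,\infty)$. Then (\ref{slow}) holds, even with exponent $\delta/2$. The rescaled manifolds converge to the asymptotic cone of $M$, which is a Euclidean cone.

Suppose that this cone is a half-line. For fixed $\tau$ the functions $\Delta v=(v-\rho)/\tau$ are uniformly Lipschitz on fixed balls, and the level sets of $d$ have diameter $o(1)$. Along a subsequence, $\Delta v$ therefore converges uniformly on annuli to a function $N_\tau(t)\in[0,n]$. By (\ref{weak}), $N_\tau\to N$ weak-$*$ in $L^\infty$ as $\tau\to0$. Since $\sigma$ is locally bounded, the sequence is good.

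\smallskip
{\it Step 5. In the remaining case $k(r)\to0$.} There are now two rays $\gamma,\bar\gamma$ from $p$ whose angle at infinity is positive. It is less than $\pi$, for otherwise they form a line, $M$ splits, and (\ref{pin}) gives $S\equiv0$. Rescale along any sequence, and let $U$ be a ball of small fixed radius about $\bar\gamma(1)$.

For $q\in U$ the function $\varphi(l)=\frac12d(q,\gamma(l))^2-\frac12l^2$ is concave. By the law of cosines in the cone, it is within $o(1)$ of an affine function on $[0,3]$. So the total variation of $\varphi'$ on $[1,2]$ is $o(1)$. Moreover, for $l\in[1,2]$ a minimizing geodesic $c_{q,l}:[0,1]\to M$ from $q$ to $\gamma(l)$ meets $\gamma$ at an angle bounded away from $0$ and $\pi$. Take the second variation along $sE(s)$, where $E$ is parallel and $E(1)=\gamma'(l)$. By (\ref{pin}) it gives $\varphi''(l)\le-c\int_0^1s^2S(c_{q,l}(s))\,ds$. Hence
$$\int_U\int_1^2\int_0^1s^2S(c_{q,l}(s))\,ds\,dl\,dq=o(1).$$
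Given a small $s_0$, choose $l$ and $s\in[s_0,2s_0]$ with $\int_US(c_{q,l}(s))\,dq=o(1)$. The map $q\mapsto c_{q,l}(s)$ moves points by at most $Cs_0$. By volume comparison it multiplies measures by at least $(1-s)^n$. Thus $S=o(1)$ on a subset of $U$ whose complement in $U$ has measure at most $Cs_0$. By (\ref{L2}), $k\le C\int_US\le o(1)+C\sqrt{s_0k}$. Since $s_0$ is arbitrary, $k\to0$.

\smallskip
{\it Step 6. The choice of scales when $k(r)\to0$.} For fixed $\tau$, the difference $v-J_\tau\beta$ and its Laplacian are $o(1)$. By the Bochner formula its Hessian is $o(1)$ in $L^2$ on fixed balls. Proposition \ref{hess}, applied to $v$ and to $-J_\tau\beta$, then shows that the distance of $\nabla^2v$ from $\{0\le H\le g\}$ is $\approx0$ in $L^2$ on annuli. Also $\nabla v\approx\nabla\rho$ in $L^2$, by (\ref{mass}), (\ref{res}) and integration by parts. So $|\nabla v|^2\approx2v$ in $L^2$.

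For the next formula evaluate $\chi$ at $\frac12\log2v\approx t$, so that $\Delta\chi$ is bounded. The Bochner formula and $k\to0$ give
\begin{multline*}
\int\chi(\Delta v)^2+\int\Delta v\langle\nabla\chi,\nabla v\rangle\\
=\int\chi\big(|\nabla^2v|^2-\Delta v+\Ric(\nabla v,\nabla v)\big)+\int\big(v-\tfrac12|\nabla v|^2\big)\Delta\chi\lesssim0 .
\end{multline*}
Here $\langle\nabla\chi,\nabla v\rangle\approx\chi'$ in $L^2$. Using (\ref{weak}), we get for every constant $\mu$
\begin{equation}\label{var}
0\le\int\chi(\Delta v-\mu)^2\lesssim\int_\R(\chi''+2\mu\chi'+\mu^2\chi)\,a .
\end{equation}
Thus $e^{-\mu t}a$ is convex for every $\mu$, that is, $\log a$ is convex. Consequently $N(t)$ increases to a limit $N_\infty\le n$.

Start from the sequence $r_i$ of Step 4. For each $j$, let $L_{ij}$ maximize $k(Lr_i)L^{-\delta}$ over $L\ge j$. Since $k(jr_i)\ge j^{2-n}k(r_i)$ and $k(Lr_i)\le L^{\delta/2}k(r_i)$, the numbers $L_{ij}$ are bounded for fixed $j$. If $i=i(j)$ grows fast enough, the new sequence $L_{ij}r_i$ satisfies (\ref{slow}) and has $a=ce^{N_\infty t}$. For this sequence, (\ref{var}) gives $\Delta v\approx N_\infty$ in $L^2$ on annuli.

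Finally fix $\tau$ and let $\tau'$ be small. By (\ref{res}), on fixed balls
$$|\Delta v_\tau-J_\tau\Delta v_{\tau'}|=\tau^{-1}|(J_\tau-1)(\rho-v_{\tau'})|\le2n\tau'/\tau+o(1).$$
Let $i\to\infty$ and then $\tau'\to0$. Small balls about $p$ have uniformly small measure, so the heat kernel bound and (\ref{res}) show that $J_\tau\Delta v_{\tau'}\to N_\infty$ uniformly on annuli. Hence $\Delta v_\tau\to N_\infty$ uniformly on annuli. The new sequence is therefore good, and the proof is complete.
\end{proof}

\section{Manifolds with pinched Ricci curvature}

The Hamilton--Ni conjecture \cite{N05,NW,N25} asserts that a complete manifold of dimension $n\ge3$ with $\Ric\ge\e Sg>0$ is compact. Completing work of Lott \cite{L} and Deruelle--Schulze--Simon \cite{DSS1}, Lee and Topping \cite{LT1} proved that {\it a complete three-manifold with $\Ric\ge\e Sg\ge0$ is compact or flat.} Deng and Ji \cite{DJ} recently proved the conjecture for K\"ahler manifolds, after partial results of Liu--Ni \cite{LN} and Yin \cite{Y}. In general it is false.

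\begin{theorem}\label{counter}
For every $n\ge4$ there is a complete noncompact manifold $(M^n,\tilde g)$ with bounded curvature such that $\Ric\ge\e S\tilde g>0$ for some $\e>0$. Its curvature decays quadratically.
\end{theorem}

The universal cover gives a simply connected example with bounded curvature. We perturb a Ricci-flat metric of Myers--Korotkin--Nicolai type, which is due to Khuri, Reiris, Weinstein and Yamada \cite{KRWY}. The main point is that it carries a nonzero, compactly supported tensor $T\ge0$ which satisfies the contracted Bianchi identity. We build $T$ from thin shells obeying Israel's constraints \cite{I}. Its positivity is then spread over $M$ by a conformal change, in the manner of Ehrlich \cite{E}.

\begin{proof}
Let $m=n-2$, and let $\Sigma=(0,\infty)\times\R/2\pi\mathbb Z$ have coordinates $(x,z)$. On $\Sigma\times T^m$ consider
$$g=g_\Sigma+\sum_{i=1}^me^{2U_i}d\phi_i^2,\qquad g_\Sigma=e^{2\nu}(dx^2+dz^2).$$
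In Steps 1--3 all metrics and their variations are invariant under $T^m$, under each $\phi_i\mapsto-\phi_i$, and under $z\mapsto-z$. Write $\p$, $\dv_0$, $\Delta_0$ for the Euclidean operators on $\Sigma$. Put $e_i=e^{-U_i}\p_{\phi_i}$ and $\varrho=e^{\sum U_i}$. The only nonzero components of the Ricci tensor are
\begin{equation}\label{ric}
\begin{aligned}
\Ric(e_i,e_i)&=-e^{-2\nu}\varrho^{-1}\dv_0(\varrho\,\p U_i),\\
\Ric|_\Sigma&=-\Delta_0\nu\,(dx^2+dz^2)-\nabla^2_{g_\Sigma}\log\varrho-\textstyle\sum dU_i^2 .
\end{aligned}
\end{equation}
Suppose that $\varrho/x$ is constant and that $\dv_0(x\,\p U_i)=0$. The latter says that $U_i$ is an axisymmetric harmonic function on $\R^2\times S^1$, with $x$ the distance to the axis. Then, by Weyl's classical computation, the system
\begin{equation}\label{nu}
\nu_x=\frac x2\sum(U_{i,x}^2-U_{i,z}^2)-\frac1{2x},\qquad\nu_z=x\sum U_{i,x}U_{i,z}
\end{equation}
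is integrable and makes $g$ Ricci-flat. As $\nu_z$ is odd in $z$, $\nu$ is single valued. We call such a $g$ a Weyl metric.

\smallskip
{\it Step 1. The background.} Take $U_i=0$ for $i\ge3$ and, with $K_0$ the modified Bessel function,
$$U_{1},U_2=\frac12\log x\mp\frac2\pi\sum_{j\ge0}\frac{(-1)^j}{2j+1}K_0\big((2j+1)x\big)\cos(2j+1)z .$$
These are the potentials of uniform rods on the parts $|z|\le\frac\pi2$ and $|z-\pi|\le\frac\pi2$ of the axis. The reflection $z\mapsto\pi-z$ interchanges them and preserves $\nu$.

On the strip $|z-\frac\pi2|<\pi$ put $x=\xi\eta$ and $z=\frac\pi2+\frac12(\xi^2-\eta^2)$, with $\xi,\eta\ge0$. Write
$$U_1=\log\xi+A_1,\quad U_2=\log\eta+A_2,\quad U_i=A_i\ (i\ge3),\quad g_\Sigma=e^{2\lambda}(d\xi^2+d\eta^2).$$
The functions $\log\xi$ and $\log\eta$ are the potentials of the two half-axes. So the $A_i$ are harmonic across the axis, and thus smooth in $(x^2,z)$. For any Weyl metric with this property, (\ref{nu}) reads
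$$d\lambda=(\eta A_{1,x}+\xi A_{2,z})\,d\xi+(\xi A_{2,x}-\eta A_{1,z})\,d\eta+dq,$$
where $q_x=\frac x2\sum(A_{i,x}^2-A_{i,z}^2)$ and $q_z=x\sum A_{i,x}A_{i,z}$. Hence $\lambda$ is smooth in $(\xi^2,\eta^2)$, $\lambda-A_1$ is constant on $\{\xi=0\}$, and $\lambda-A_2$ is constant on $\{\eta=0\}$. After these constants are added to $U_1$ and $U_2$, the metric is smooth in the coordinates $(\xi e^{i\phi_1},\eta e^{i\phi_2})\in\mathbb C^2$, $\phi_3,\dots,\phi_m$.

This chart and its mirror image under $z\mapsto-z$ cover $\{x=0\}$. They define a manifold $M$ without boundary on which $x$ is proper. For our background the two constants agree by symmetry, and we make them zero by the choice of the constant in $\nu$. From now on $g$ denotes this Ricci-flat metric.

\smallskip
{\it Step 2. The tensor $T$.} Consider a hypersurface $x=\gamma(z)$, with unit normal $\mathbf n$ pointing toward larger $x$ and mean curvature $H=\dv\mathbf n$. Its principal directions are the unit tangent $e_0$ of the graph and $e_1,\dots,e_m$. The principal curvatures satisfy $\kappa_i=\mathbf n(U_i)$ for $i\ge1$, so $H-\kappa_0=\mathbf n(\log x)>0$. We claim that there is a smooth, even, periodic $\gamma>0$ with
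\begin{equation}\label{neg}
\min(H-\kappa_1,H-\kappa_2)<0\quad\text{everywhere}.
\end{equation}

Up to a positive factor, $H-\kappa_1=\kappa_0+\mathbf n(U_2)$ is the geodesic curvature of the graph in the metric $e^{2U_2}g_\Sigma=\eta^2e^{2\Lambda}(d\xi^2+d\eta^2)$. Here $\Lambda=\lambda+A_2=\lambda-A_1$ is even in $\xi$ and vanishes at $\xi=0$. So $|\Lambda_\xi|+|\Lambda_\eta|\le C\xi$ for $0\le z\le\frac\pi2$ and $\xi\le1$. For a curve $\xi=\xi(\eta)$, the inequality $H-\kappa_1<0$ means
$$\xi''>(1+\xi'^2)\big(\Lambda_\xi-\xi'\Lambda_\eta-\xi'/\eta\big).$$
Take the arc $\xi=\delta\eta^{-1/2}e^{-L\eta}$ between $z=\frac\pi2$ and $z=0$, with $L^2>2C+1$ and $\delta$ small. On it $\xi\le\min(\eta,\delta^{2/3})$ and $\xi'=-\xi(\frac1{2\eta}+L)$, so $\xi'^2\le\frac13$. The left side minus the right side is then at least $\xi$ times
$$\frac3{4\eta^2}+\frac L\eta+L^2-\frac43\Big(C+\frac1{2\eta^2}+\frac L\eta\Big)=\frac1{12}\Big(\frac1\eta-2L\Big)^2+\frac23(L^2-2C)>0 .$$

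Along the arc $z$ decreases in $\eta$, while $x=\delta\eta^{1/2}e^{-L\eta}$ first increases and then decreases. Thus the arc is a graph $x=\gamma(z)$ over $[0,\frac\pi2]$ with $\gamma'(0)>0>\gamma'(\frac\pi2)$. Extend it by reflections in $z=0$ and $z=\frac\pi2$. Then (\ref{neg}) holds away from the corners, and at each corner $\gamma'$ jumps upward.

Condition (\ref{neg}) has the form $\gamma''>\Phi(z,\gamma,\gamma')$ with $\Phi$ locally Lipschitz. Convolve $\gamma$ with an even kernel $\omega$ which is supported in $[-l,l]$ and nonincreasing in $|z|$. Near a corner $z_0$ with jump $j>0$, up to errors $o(1)$ as $l\to0$, the function $\gamma''$ gains $j\omega(z-z_0)$, while $\gamma'$ changes by at most $lj\omega(z-z_0)$. So (\ref{neg}) holds everywhere for small $l$, which proves the claim.

Let $y=x-\gamma(z)$. By (\ref{neg}) and a partition of unity, there are positive even functions $\theta_1,\dots,\theta_m$ of $z$, with sum one, such that $\sum_{i\ge1}\theta_i(H-\kappa_i)<0$ on all level sets of $y$ near $\{y=0\}$. On these level sets define $\theta_0>0$ and $J>0$ by
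$$\sum_{a=0}^m\theta_a(H-\kappa_a)=0,\qquad e_0(\log J)=\sum_{i=1}^m(\theta_0-\theta_i)\,e_0(U_i),\qquad J|_{z=0}=1 .$$
The right side of the second equation is odd in $z$, so $J$ is even and periodic. Put
$$\Pi=J\sum_{a=0}^m(1+\theta_0-\theta_a)\,e_a\otimes e_a .$$
The first equation says that $\Pi$ is orthogonal to the second fundamental form. The second says that $\Pi$ is divergence free on each level set. Hence $\langle\Pi,\nabla X\rangle$ integrates to zero over each level set, for every vector field $X$ on $M$. By the coarea formula, $\chi(y)|\nabla y|\Pi$ is divergence free on $M$, where $\chi\ge0$ is a bump function supported near $0$. This tensor equals $\frac12(\tr T)g-T$ for
$$T=\chi(y)|\nabla y|J\Big((1+\theta_0)\,\mathbf n\otimes\mathbf n+\sum_{a=0}^m\theta_a\,e_a\otimes e_a\Big).$$
Thus $T\ge0$ has compact support in $\{x>0\}$, is positive definite somewhere, and satisfies
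\begin{equation}\label{T}
\dv T=\tfrac12d\tr T .
\end{equation}

\smallskip
{\it Step 3. A deformation with $\Ric=sT+O(s^2)$.} We first solve the linearized equation $\Ric'(h)=T$. Put $\tau_i=xe^{2\nu}T(e_i,e_i)$. By (\ref{ric}), the torus components of this equation are
\begin{equation}\label{lin}
\dv_0(x\,\p\dot U_i+\dot\varrho\,\p U_i)=-\tau_i,\qquad\dot\varrho=x\textstyle\sum\dot U_i .
\end{equation}
Their sum is $\Delta_0\dot\varrho=-\sum\tau_i$. Fix an even solution $\dot\varrho$. On each of the two ends of $\Sigma$ it is harmonic, so it equals $c_\pm x$ plus the real part of a single valued holomorphic function of $x+iz$. Hence there is a vector field $Y$ on $\Sigma$, invariant under $z\mapsto-z$, which on the ends is conformal and satisfies $\dot\varrho=c_\pm x+Y(x)$.

Substitute $\dot U_i=Y(U_i)+V_i$. By conformal invariance of the equation $\dv_0(\varrho\,\p U_i)=0$, (\ref{lin}) becomes $\dv_0(x\,\p V_i)=f_i$ with $f_i\in C_c^\infty(\Sigma)$. For $i<m$ solve this with the Green's function of $\R^2\times S^1$. Define $V_m$ by $\sum V_i=(\dot\varrho-Y(x))/x$. Its equation then follows by summation. Each $V_i$ is harmonic across the axis and has the form $a_i\log x+b_i+O(e^{-x})$ at infinity, with the corresponding estimates for derivatives. On each end $\sum V_i$ is constant.

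Let $h_0=2\sum\dot U_ie^{2U_i}d\phi_i^2$. The tensor $E=T-\Ric'(h_0)$ has components only along $\Sigma$. It satisfies (\ref{T}), because $g$ is Ricci-flat. Write
$$E=E_0(dx^2+dz^2)+x^{-1}\big(E_1(dx^2-dz^2)+2E_2\,dx\,dz\big).$$
Then (\ref{T}) says that $E_{1,z}=E_{2,x}$ and $E_0=-E_{1,x}-E_{2,z}$. As $E_2$ is odd in $z$, there is a function $\psi$ with $d\psi=E_1dx+E_2dz$. By (\ref{ric}),
\begin{equation}\label{psi}
\Ric'(2\psi g_\Sigma)=-\Delta_0\psi\,(dx^2+dz^2)+x^{-1}\big(\psi_x(dx^2-dz^2)+2\psi_z\,dx\,dz\big),
\end{equation}
which is $E$. So $h=h_0+2\psi g_\Sigma-L_Yg$ solves $\Ric'(h)=T$.

On each end, $h$ is $2\sum V_ie^{2U_i}d\phi_i^2$ plus a multiple of $g_\Sigma$. Let $g_s^\pm$ be the Weyl metrics there with potentials $U_i+sV_i$. By (\ref{psi}), their derivative at $s=0$ differs from $h$ by a constant multiple of $g_\Sigma$. We choose the constants in $\nu$ so that $g_s^\pm=g+sh+O(s^2)$ locally. Join $g_s^\pm$ to $g+sh$ by fixed cutoff functions of $x$. Then multiply $d\phi_1^2$ and $d\phi_2^2$ everywhere by the constants $1+O(s)$ from Step 1, which does not change the local geometry. We obtain a smooth family of metrics $g_s$ on $M$, with $g_0=g$, such that
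$$\Ric(g_s)=sT+O(s^2),\qquad\Ric(g_s)=0\ \text{ outside a fixed compact set}.$$
For large $x$, (\ref{nu}) gives $e^\nu\sim cx^\mu$ with $\mu=\mu(s)\ge-\frac12$. The derivatives of $\nu$ and $U_i$ of order $j\ge1$ are $O(x^{-j})$, uniformly in small $s$. Hence $g_s$ is complete and $|\nabla^2x|\le C|\nabla x|^2$ for large $x$. Its curvature is $O(x^{-2-2\mu})$, while the distance grows like $x^{1+\mu}$.

\smallskip
{\it Step 4. The conformal change.} Let $D$ be an open ball with $T>0$ on $\overline D$. Take a Morse function $f$ on $M$ equal to $x$ outside a compact set. After a compactly supported diffeomorphism, its finitely many critical points lie in $D$. Then $|\nabla^2f|\le C|\nabla f|^2$ on $M\setminus D$ with respect to $g_s$, for all small $s$.

Put $w=\tau e^{-Lf}$ and $\mathcal L_sw=(n-2)\nabla^2w+(\Delta w)g_s$, computed in $g_s$. Since $\nabla^2w=w(L^2df^2-L\nabla^2f)$, we can fix $L$ so large that
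\begin{equation}\label{conf}
\tfrac12L^2w|\nabla f|^2g_s\le\mathcal L_sw\le nL^2w|\nabla f|^2g_s\quad\text{on }M\setminus D .
\end{equation}
Next fix $\tau>0$ so small that $T+\mathcal L_0w>0$ on $\overline D$, and hence on $M$. With $u=1+sw$, the metric $\tilde g=u^{-2}g_s$ has
$$\Ric(\tilde g)=\Ric(g_s)+\frac su\Big(\mathcal L_sw-(n-1)\frac{sw}uL^2w|\nabla f|^2g_s\Big).$$
Let $s>0$ be small. Outside a fixed compact set the first term vanishes. There, by (\ref{conf}), the Ricci eigenvalues are positive and their ratios are at most $4n$. On that compact set, $\Ric(\tilde g)=s(T+\mathcal L_0w)+O(s^2)>0$. So $\Ric(\tilde g)$ is positive and uniformly pinched. Finally, $u-1$ and its derivatives decay exponentially in $x$, so $\tilde g$ is complete and has quadratic curvature decay.
\end{proof}

Compactness returns once the Ricci pinching is strong enough. The theorem of Chen and Zhu \cite{CZ} requires bounded curvature, and that both the Weyl tensor and $\Ric_0$ be small compared with $S$. Only the condition on $\Ric_0$ is needed. A localized almost-Schur argument is also the first step of \cite{DJ} in the K\"ahler case.

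\begin{theorem}\label{sharp}
Let $(M^n,g)$ be complete, with $n\ge3$. Assume that $S\ge0$ and $|\Ric|^2\le cS^2$ for some $c<\frac1{n-1}$. Then $M$ is compact or Ricci-flat.
\end{theorem}

The cylinder $\R\times S^{n-1}$ shows that this fails for $c=\frac1{n-1}$.

\begin{proof}
The hypothesis says that $|\Ric_0|\le\theta S/\sqrt{n(n-1)}$ with $\theta<1$. It implies $\Ric\ge\frac{1-\theta}nSg$, so by \cite{LT1} we may take $n\ge4$. Suppose that $M$ is noncompact and $S(p)>0$. Balls are centered at $p$. Choose $\alpha\in(n-4,n-2)$ so close to $n-4$ that
$$\theta':=\frac{2\theta}{n-2}\cdot\frac{n+\alpha}{n-\alpha}<1,$$
and put $\beta=\frac\alpha{n-2}$. We claim that if $\Gamma\ge1$ is smooth and superharmonic on $B_{3r}$, with mean at most $A$ over $B_{2r}$, then
\begin{equation}\label{claim}
\int_{B_r}S^2\Gamma^\beta\le C(n,\theta,\alpha,A)\,r^{-4}|B_r| .
\end{equation}
To prove this, scale to $r=1$ and normalize the measure so that $|B_1|=1$.

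First we show that $\int_{B_2}S^{1/4}\le C$. Use polar coordinates about a point at distance $3$ from $p$. Let $\ell$ be the minimum of $5$ and the cut time of a radial geodesic. Only geodesics with $\ell\ge1$ meet $B_2$. The second variation formula gives $\int_0^\ell t^2(\ell-t)^2S\,dt\le C$, so $\int_0^\ell S^{1/4}dt\le C$ by H\"older's inequality. The $(n-1)$-st root of the volume density is concave on $[0,\ell]$, so the maximum of the density is at most $n$ times its mean. Integrating over all directions gives the bound.

Now let $w=\Gamma^\beta$, $I(t)=\int_{B_t}S^2w$ and $1\le s<t\le2$. By (\ref{bianchi}) and Proposition \ref{weight}, for $v\in C_c^\infty(B_t)$,
$$\Big|\int S\Delta v\Big|=\frac{2n}{n-2}\Big|\int\langle\Ric_0,\nabla^2v\rangle\Big|\le\theta'I(t)^{1/2}\Big(\int(\Delta v)^2w^{-1}\Big)^{1/2}.$$
In $L^2(B_t,w)$, the orthogonal complement of the functions $w^{-1}\Delta v$ consists of harmonic functions. The projection $h$ of $S$ to this complement therefore satisfies $\|h\|^2\ge(1-\theta'^2)I(t)$. On the other hand, by the mean value inequality,
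$$\|h\|^2=\int_{B_t}Shw\le\|h\|\Big((I(t)-I(s))^{1/2}+C(t-s)^{-n/2}\int_{B_s}Sw\Big).$$
With $a=\frac{3+\beta}{7+\beta}<\frac12$ we have $Sw=(S^2w)^a(S^{1/4})^{(1-\beta)(1-a)}\Gamma^{\beta(1-a)}$. So $\int_{B_s}Sw\le CI(t)^a$ by H\"older's inequality, and
$$(1-\theta'^2)I(t)\le2(I(t)-I(s))+C(t-s)^{-n}I(t)^{2a}.$$
By Young's inequality, $I(s)\le\vartheta I(t)+C(t-s)^{-n/(1-2a)}$ with $\vartheta<1$. Iterating along the radii $2-q^j$, with $q<1$ close to $1$, gives $I(1)\le C$. This proves (\ref{claim}).

Return to the original scale and fix $0\le\psi\in C_c^\infty(B_1)$, $\psi\not\equiv0$. For large $r$ take a smooth domain with $B_{3r}\subset\Omega\subset B_{4r}$. Solve $-\Delta u=\psi$ and $-\Delta\phi=1$ on $\Omega$ with zero boundary values. The Busemann function $b$ of a ray from $p$ satisfies $\Delta e^{b/r}\ge r^{-2}e^{b/r}$, so $\phi\le Cr^2$ by the maximum principle. Hence $\int u=\int\psi\phi\le Cr^2$, and (\ref{claim}) applies to $\Gamma=1+r^{-2}|B_r|u$.

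Near $p$ the function $u$ has a positive lower bound independent of $r$, again by the maximum principle. So (\ref{claim}) gives $(r^{-2}|B_r|)^\beta\le Cr^{-4}|B_r|$, that is,
$$r^2\le C\big(r^{-2}|B_r|\big)^{1-\beta}\le Cr^{n-2-\alpha}.$$
As $\alpha>n-4$, this is false for large $r$.
\end{proof}

\section{Discussions}

For $n\ge4$, let $\e_n$ be the supremum of those $\e$ for which some complete noncompact $n$-manifold has $\Ric\ge\e Sg>0$. This inequality implies $|\Ric_0|^2\le\frac{n-1}n(1-n\e)^2S^2$. So Theorems \ref{counter} and \ref{sharp} give
$$0<\e_n\le\frac{n-2}{n(n-1)}.$$
We have not determined $\e_n$. Our examples are small perturbations of a nonflat Ricci-flat metric, and so have sectional curvatures of both signs. We do not know whether Ricci pinching together with $K\ge0$ forces a complete manifold to be compact or flat. The proof of Theorem \ref{sec} uses the full strength of (\ref{pin}) in Steps 1, 2 and 5.

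\begin{thebibliography}{DLSST}
\bibitem[BS]{BS} S. Brendle and R. Schoen, {\it Sphere theorems in geometry}, Surveys in Differential Geometry XIII (2009), Theorem 7.4.
\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, {\it Complete Riemannian manifolds with pointwise pinched curvature}, Invent. Math. 140 (2000).
\bibitem[C]{C} S.-S. Chern, {\it On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg 20 (1955).
\bibitem[DT]{DT} C. De Lellis and P. Topping, {\it Almost-Schur lemma}, arXiv:1003.3527.
\bibitem[DJ]{DJ} Y. Deng and R. Ji, {\it Complete K\"ahler manifolds with pinched Ricci curvature}, arXiv:2610.40419.
\bibitem[DLSST]{DLSST} A. Deruelle, M.-C. Lee, F. Schulze, M. Simon and P. Topping, {\it PIC1 pinched manifolds are flat or compact}, arXiv:2603.22086.
\bibitem[DSS1]{DSS1} A. Deruelle, F. Schulze and M. Simon, {\it Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds}, Duke Math. J. (2025).
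\bibitem[DSS2]{DSS2} A. Deruelle, F. Schulze and M. Simon, {\it On the Hamilton--Lott conjecture in higher dimensions}, arXiv:2403.00708.
\bibitem[E]{E} P. Ehrlich, {\it Metric deformations of curvature I}, Geom. Dedicata 5 (1976).
\bibitem[GW]{GW} R. Greene and H. Wu, {\it $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem[H]{H} R. Hamilton, {\it Convex hypersurfaces with pinched second fundamental form}, Comm. Anal. Geom. 2 (1994).
\bibitem[I]{I} W. Israel, {\it Singular hypersurfaces and thin shells in general relativity}, Nuovo Cimento B 44 (1966).
\bibitem[KRWY]{KRWY} M. Khuri, M. Reiris, G. Weinstein and S. Yamada, {\it Gravitational solitons and complete Ricci flat Riemannian manifolds of infinite topological type}, arXiv:2204.08048.
\bibitem[LT1]{LT1} M.-C. Lee and P. Topping, {\it Three-manifolds with non-negatively pinched Ricci curvature}, arXiv:2204.00504.
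\bibitem[LT2]{LT2} M.-C. Lee and P. Topping, {\it Manifolds with PIC1 pinched curvature}, arXiv:2211.07623.
\bibitem[LY]{LY} P. Li and S.-T. Yau, {\it On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem[LN]{LN} G. Liu and L. Ni, {\it Ricci pinching on complete K\"ahler manifolds}, arXiv:2610.16563.
\bibitem[L]{L} J. Lott, {\it On 3-manifolds with pointwise pinched nonnegative Ricci curvature}, arXiv:1908.04715.
\bibitem[N05]{N05} L. Ni, {\it Ancient solutions to K\"ahler-Ricci flow}, Math. Res. Lett. 12 (2005), Remark 3.1.
\bibitem[N25]{N25} L. Ni, {\it Is a complete Riemannian manifold with positively pinched Ricci curvature compact}, arXiv:2510.10279.
\bibitem[NW]{NW} L. Ni and B. Wu, {\it Complete manifolds with nonnegative curvature operator}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem[SC]{SC} L. Saloff-Coste, {\it Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.
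\bibitem[Y]{Y} H. Yin, {\it Ricci pinching on complete K\"ahler manifolds with nonnegative bisectional curvature}, arXiv:2610.22969.
\end{thebibliography}

\end{document}
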